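\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\brac}[1]{\left(#1\right)}
\newcommand{\scalar}[1]{\langle #1 \rangle}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{On lattice packings of convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study lattice packings of an arbitrary centrally-symmetric convex
body in $\RR^n$. First, we attach to the body a convex depth function
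whose level sets grow at a bounded exponential rate and whose normals
are isotropic. Second, given a random lattice with about $n^2$ points
in the body, we construct a linear map of bounded determinant after
which only the origin remains. Third, we deduce that the body has a
lattice packing of density at least $c n^2 2^{-n}$. This proves a
conjecture of Klartag, and improves Schmidt's bound by a factor of
order $n$.
\end{abstract}


\section{Introduction}

This note is concerned with how densely the translates of a
high-dimensional convex body can be packed along a lattice. Let
$K \subset \RR^n$ be a convex body, and write $|K|$ for its volume.
A lattice $L$ \emph{packs} $K$ if the sets $x+K$, $x \in L$, have
disjoint interiors. The \emph{lattice packing density} $\delta_L(K)$
is the supremum of $|K|/\det L$ over all such lattices, where $\det L$
is the covolume. When $K=-K$, a lattice packs $K/2$ exactly when it
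has no non-zero point in the interior of $K$.

\medskip

The Minkowski--Hlawka theorem \cite{Hlawka} gives
$\delta_L(K) \geq 2^{-n}$ for all centrally-symmetric $K$. Schmidt
\cite{Schmidt58,Schmidt63} raised this to $cn2^{-n}$, and this has
remained the best general bound for lattices. For packings by
arbitrary translates, Schildkraut \cite{Schildkraut} obtained
$cn\log n \cdot 2^{-n}$, extending the Euclidean result of
\cite{CJMS}. More is known for particular bodies. The unit balls of
$l_p^n$ with $p>2$ admit exponential improvements \cite{EOR}. For the
Euclidean ball, Klartag \cite{Klartag-packing} proved the bound
$cn^2 2^{-n}$ by means of a stochastically evolving ellipsoid, and a
further factor $\log\log n$ was gained in \cite{AGZ,GGS} using
cyclotomic symmetries. Klartag conjectured in
\cite[Section 1]{Klartag-packing} that his theorem is valid for every
centrally-symmetric convex body. We prove this conjecture.

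\begin{thm} \label{thm:main}
Let $K \subset \RR^n$ be a centrally-symmetric convex body of volume
at most $cn^2$. Then there is a lattice $L$ of covolume one with
$L \cap K = \set{0}$. Consequently, every centrally-symmetric convex
body $K \subset \RR^n$ satisfies:
\[
\delta_L(K) \geq c n^2 2^{-n}.
\]
Here $c>0$ is a universal constant.
\end{thm}

A lattice packs $K$ if and only if it packs $(K-K)/2$. The
Rogers--Shephard inequality $|K-K| \leq \binom{2n}{n}|K|$ \cite{RS}
therefore yields:

\begin{cor}
Every convex body $K \subset \RR^n$ satisfies
$\delta_L(K) \geq c n^{5/2} 4^{-n}$.
\end{cor}

Our proof needs a measure of depth. In a special case, one is supplied
by the study of $2$-convex bodies by Klartag and
E.~Milman \cite{KM}. Following \cite{ABV}, they control volumes by
applying the Brunn--Minkowski inequality to the set of midpoints of
two subsets of the body, and they then choose a position in which the
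resulting estimate is uniform over all directions. In this way they
show \cite[Lemmas 2.2 and 2.3]{KM} that a body which is $2$-convex
with constant $\alpha$, and has identity covariance, contains a
Euclidean ball of radius $c\sqrt{\alpha n}$. For us this means that
$n(\norm{x}_K-1)$ is a good measure of depth. Raising its level by one
changes the volume by a bounded factor, and it is
$C\sqrt{n/\alpha}$-Lipschitz, so it is stable under small linear maps.

The norm of a general body is not stable in this sense. We therefore
work with parallel bodies rather than with dilates,
and we choose their Euclidean structure by an extremal problem. For a
positive-definite matrix $S$, define:
\begin{equation} \label{eq:h}
h_S(x) = \max_{\xi \neq 0}
\frac{\scalar{x,\xi} - \norm{\xi}_K^*}{|S\xi|},
\qquad \norm{\xi}_K^* = \max_{y \in K} \scalar{y,\xi}.
\end{equation}
This is the signed distance to $\partial K$ in the norm
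$|S^{-1}\cdot|$, and $u = S \nabla h_S$ is a unit vector almost
everywhere. Put $\omega(t) = \min\{e^{-t/2}, e^{-2t}\}$. The following
is a weighted relative of the minimal surface area position
\cite{Petty,GP}.

\begin{prop} \label{prop:position}
For any centrally-symmetric convex body $K \subset \RR^n$ there is a
positive-definite $S$ such that:
\[
\int_{\RR^n} \omega(h_S) \, dx = 9|K|, \qquad
\int_{\RR^n} \omega(h_S) \, u \otimes u \, dx = \frac{9|K|}{n} I.
\]
\end{prop}

Now take a random lattice with about $\delta n^2$ points in $K$. As in
\cite{Klartag-packing}, we exploit the $n^2$ parameters of a linear
map. Since $h_S$ is convex, each lattice point is kept outside $K$ by
one linear inequality on the map. It is natural to push every
offending point along its own normal. Together these pushes change the
depth of any other point by about $\sqrt{\delta}$, so for constant
$\delta$ they create new offenders, which have to be pushed in turn.
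We carry out a slowly growing number of such rounds. Each round uses a
separate random portion of the points, a small Gaussian matrix is
added after each round, and in the end we average over these choices.
Sample splitting of this kind is familiar from the golfing scheme
\cite{Gross}, and the centering of each round is in the spirit of the
Onsager correction in \cite{Bolthausen}.

The procedure is easy to analyze for a Poisson process. A random
lattice is close to a Poisson process in total variation only on sets
containing $O(n)$ points (see \cite{Klartag-Poisson}), which is far
too few. We use only that its correlations of order $n^{0.85}$ are
nearly Poissonian. The added Gaussians make this sufficient, by the
known principle that smoothing turns agreement of moments into
agreement of distributions (compare \cite{DKN,WY}). Apart from
classical results, our only external input is the recent solution of
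the Kannan--Lov\'asz--Simonovits conjecture \cite{BKL}.

\medskip

Section \ref{sec:depth} contains the geometry of the depth function.
The rounds of corrections are defined in Section \ref{sec:corr}, and
analyzed for a Poisson process in Section \ref{sec:Poisson}. Section
\ref{sec:lattice} transfers the estimates to random lattices, and
Section \ref{sec:proof} completes the proof of Theorem \ref{thm:main}.
The letters $c,C$ stand for positive universal constants which may
differ between occurrences, while constants with a subscript are
fixed. By the Minkowski--Hlawka theorem we may, and do, assume that $n$
is large. We write $D_n$ for the Euclidean unit ball,
$t_+ = \max\{t,0\}$, and $x \otimes y$ for the matrix $(x_iy_j)$. The
space $\M$ of $n \times n$ matrices carries the Hilbert--Schmidt norm
$|\cdot|$. The operator norm is $\norm{\cdot}$, and $\norm{\cdot}_k$
is the $L_k$-norm of a random variable.


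\section{The depth function} \label{sec:depth}

Fix a centrally-symmetric convex body $K \subset \RR^n$. The function
$h=h_S$ in (\ref{eq:h}) is even and convex, $K = \set{h \leq 0}$, and:
\begin{equation} \label{eq:Lip}
|h(x)-h(y)| \leq |S^{-1}(x-y)|.
\end{equation}
Any maximizer $\xi$ in (\ref{eq:h}) gives a subgradient $\xi/|S\xi|$.
Thus at a point of differentiability the maximizer is unique up to
scaling, and $u = S\xi/|S\xi|$. Denote $K_t = \set{h \leq t}$ and
$g_S(t) = |K_t|/|K|$. For $t \geq 0$ we have $K_t = K + tSD_n$.

\begin{lem} \label{lem:midpoint}
If $g_S(1) \geq e$, then $g_S(t) \leq e^t$ for $t \leq 0$. If
$g_S(1) = e$, then $g_S(t) \leq e^{t+1}$ for all $t$.
\end{lem}

\begin{proof}
The midpoint of a point of $K_s$ and a point of $K_t$ lies in
$K_{(s+t)/2}$. Hence, by Brunn--Minkowski:
\[
\sqrt{|K_s|\,|K_t|} \leq \left| \frac{K_s+K_t}{2} \right|
\leq |K_{(s+t)/2}|.
\]
So $\log g_S$ is concave and non-decreasing, and it vanishes at $0$.
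Outside $[0,1]$ it lies below the line $t \log g_S(1)$, and inside
$[0,1]$ it is at most $\log g_S(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:position}]
Set $\varphi(t) = \int_t^\infty \omega(s)\,ds/s$ for $t>0$, and
$\varphi(t) = \int_{|t|}^1 \omega(-s)\,ds/s$ for $t<0$. Then
$t\varphi'(t) = -\omega(t)$, and $\varphi \geq -2\omega$ on the
negative half-line. Consider:
\[
F(S) = \frac{9}{n} \log\det S - \frac{1}{|K|} \int_{\RR^n}
\varphi(h_S) \, dx.
\]
The integral converges. Indeed, $h_S/h_I$ lies between two positive
constants, $h_I$ is the signed Euclidean distance, and the singularity
of $\varphi$ is logarithmic. By dominated convergence $F$ is
continuous.

Let $M$ be symmetric and let $S_\eps^2 = S(I+\eps M)S$. Off
$\partial K$, the function $\log|h_{S_\eps}(x)|$ is Lipschitz in
$\eps$ near $0$, uniformly in $x$. Whenever the maximizer in
(\ref{eq:h}) is unique, its derivative at $0$ is
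$-\scalar{Mu,u}/2$. Dominated convergence gives:
\begin{equation} \label{eq:variation}
2 \frac{d}{d\eps}\Big|_{\eps=0} F(S_\eps) = \frac{9}{n} \tr M -
\frac{1}{|K|} \int \omega(h_S) \scalar{Mu,u} \, dx.
\end{equation}

We maximize $F$ over the non-empty set of all $S$ with
$g_S(1) \geq e$. On this set Lemma \ref{lem:midpoint} gives
$\int_K \omega(h_S) \leq 2|K|$, and so:
\[
F(S) \leq \frac{9}{n}\log\det S + 4 - \varphi(1)(g_S(1)-1).
\]
Also $g_S(1) \geq c(K)\norm{S}$ for some $c(K)>0$. Hence $\norm{S}$
and $1/\det S$ are bounded along a maximizing sequence, and the
maximum is attained. Suppose that $g_S(1)=e$ at the maximizer. Then,
by Lemma \ref{lem:midpoint}:
\[
\frac{1}{|K|} \int \omega(h_S)\,dx
= \int_{-\infty}^\infty (-\omega'(t)) g_S(t) \, dt \leq 3e < 9.
\]
By (\ref{eq:variation}) with $M=I$, a slight dilation of $S$ would
increase $F$, which is impossible. The maximizer is therefore an
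interior point, and (\ref{eq:variation}) vanishes for all $M$. This is
the second identity, and the first is its trace.
\end{proof}

From now on $h=h_S$ is given by Proposition \ref{prop:position}. The
probability measure
\[
d\mu = \frac{\omega(h)}{9|K|} \, dx
\]
is even and log-concave, and $\int u \otimes u \, d\mu = I/n$.
Replacing $K$ by a linear image $TK$ and $S^2$ by $TS^2T^*$ changes
$u$ by an orthogonal map. We may thus assume in addition that $\mu$ is
\emph{isotropic}, that is, $\int x \otimes x \, d\mu = I$.

Write $\omega(h) = e^{-U}$. Then $\nabla U = \gamma \nabla h$ with
$\gamma \in \set{1/2,2}$ almost everywhere, and integration by parts
gives $\int \nabla U \otimes x \, d\mu = I$. Therefore
$S = \int \gamma \, u \otimes x \, d\mu$, and by Cauchy--Schwarz:
\begin{equation} \label{eq:S-small}
\norm{S} \leq 2/\sqrt{n}.
\end{equation}

We will use the following result of Bizeul, Klartag and Lehec
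\cite[Theorem 1.1]{BKL}, whose proof builds on work of Song and Zhang.

\smallskip
\noindent\textbf{Theorem (KLS).} \emph{Every isotropic log-concave
probability measure $\mu$ on $\RR^n$ satisfies
$\Var_\mu f \leq C \int |\nabla f|^2 d\mu$ for all locally Lipschitz
$f \in L_2(\mu)$.}
\smallskip

In particular, for every symmetric $M$ and, by \cite{GM}, for every
$1$-Lipschitz $f$:
\begin{equation} \label{eq:KLS}
\Var_\mu \scalar{Mx,x} \leq C|M|^2, \qquad
\mu\set{ \Big|f - \int f d\mu\Big| \geq t } \leq Ce^{-ct}.
\end{equation}
Taking $f(x)=|x|$, we get $\mu\{\,|\,|x|-\sqrt n\,| \geq t\} \leq
Ce^{-ct}$.

The effect of a small linear map on $h(x)$ is governed by the matrix
$v_0(x) = u(x) \otimes x/\sqrt{n}$. Its distribution need not be
evenly spread in $\M$, so we damp its large directions. Let
$\Sigma = \int v_0 \otimes v_0 \, d\mu$, an operator on $\M$, and put:
\[
W = (I+n^2\Sigma)^{-1/2}, \qquad v(x) = Wv_0(x).
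\]
With each $b \in \M$ we associate the matrices $B = n^{-1/2}Wb$ and
$A = SB$. Since
$\scalar{\nabla h(y),Ay} = \scalar{u(y),By} = \scalar{v(y),b}$,
convexity gives at each point of differentiability:
\begin{equation} \label{eq:convex}
h(y+Ay) \geq h(y) + \scalar{v(y),b}.
\end{equation}

\begin{lem} \label{lem:v}
Let $a \in \M$ with $|a|=1$. Then:
\begin{enumerate}
\item $\int \scalar{v,a}^2 d\mu \leq n^{-2}$.
\item $\mu\set{\sqrt{n}\,|\scalar{v,a}| \geq t} \leq Ce^{-ct}$ for all
$t>0$.
\item $|v(x)| \leq |x|/\sqrt{n}$, and
$\mu\set{c_1 \leq |v| \leq 2} \geq 1 - C\exp(-cn^{1/4})$, where
$c_1>0$ is a universal constant.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) holds since $W\Sigma W \leq n^{-2}I$. For (2), note that
$\sqrt{n}\,|\scalar{v(x),a}| \leq |(Wa)x|$. As $|Wa| \leq 1$, the
right-hand side is a $1$-Lipschitz function of mean at most $1$, and
(\ref{eq:KLS}) applies.

The first assertion of (3) is clear, as $\norm{W} \leq 1$. By
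Cauchy--Schwarz:
\[
|v|^2 \geq \frac{|v_0|^4}{|v_0|^2 + n^2\scalar{\Sigma v_0,v_0}}.
\]
We have $1/2 \leq |v_0| \leq 2$ outside a set of measure
$Ce^{-c\sqrt{n}}$. Moreover,
$n^2\scalar{\Sigma v_0(y),v_0(y)} \leq \norm{N(y)}$, where:
\[
N(y) = \int \scalar{x,y}^2 \, u(x) \otimes u(x) \, d\mu(x).
\]
For a unit vector $\theta$ we have
$\int \scalar{u,\theta}^4 d\mu \leq 1/n$ and
$\int \scalar{x,\theta}^4 d\mu \leq C$. It follows that the seminorm
$\norm{N(y)}^{1/2}$ is $Cn^{-1/4}$-Lipschitz. By (\ref{eq:KLS}), it is
enough to show that $\int \norm{N} \, d\mu \leq C$.

The mean $\bar N = \int |x|^2 u \otimes u \, d\mu$ satisfies:
\[
\scalar{\bar N\theta,\theta} = 1 + \int (|x|^2-n)\scalar{u,\theta}^2
d\mu \leq 1 + \sqrt{Cn} \cdot n^{-1/2} \leq C.
\]
The $(i,j)$ entry of $N(y)$ is $\scalar{M_{ij}y,y}$, where:
\[
M_{ij} = \frac{\delta_{ij}}{n} I + \int u_iu_j (x \otimes x - I)\,d\mu.
\]
Testing against symmetric matrices and using (\ref{eq:KLS}), we see
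that the last integral has Hilbert--Schmidt norm at most
$C(\int u_i^2u_j^2 d\mu)^{1/2}$. Thus $\sum_{i,j}|M_{ij}|^2 \leq C$. A
second use of (\ref{eq:KLS}) gives $\int |N-\bar N|^2 d\mu \leq C$,
and the lemma follows.
\end{proof}

We also record a covering estimate. It is Hartzoulaki's bound, with
its standard proof (see \cite[Chapter 3]{BGVV}).

\begin{lem} \label{lem:net}
There is a set $\mathcal N \subset K$ of at most $2\exp(n^{5/6})$
points with $K \subset \mathcal N + 24n^{2/3}D_n$.
\end{lem}

\begin{proof}
The uniform probability measure on $K$ is at most $9\mu$, so the mean
of $|x|$ over $K$ is at most $3\sqrt{n}$. Under the probability
measure with density proportional to $e^{-\norm{x}_K}$, the mean of
$|x|$ is $n+1$ times as large. Hence this measure gives mass at least
$1/2$ to the open ball of radius $R = 12n^{3/2}$. Let $\mathcal N$ be
a maximal $r$-separated subset of $K$, with $r=24n^{2/3}$. The
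translates of that ball by $(2R/r)z$, $z \in \mathcal N$, are
disjoint, and each has mass at least $e^{-2R/r}/2$.
\end{proof}


\section{Successive corrections} \label{sec:corr}

We fix a large universal constant $C_0$, and then a small universal
constant $\delta \in (0,1)$ depending on $C_0$. Let $\rho$ be the
measure on $\RR^n$ with constant density $\delta n^2/(9|K|)$. Thus:
\begin{equation} \label{eq:rho}
\omega(h) \, d\rho = \delta n^2 \, d\mu.
\end{equation}
We discard the null set where $h$ is not differentiable, and define:
\begin{align*}
\Omega &= \{ x \; ; \; x_1>0, \ h(x) \leq n^{4/5} \}, \\
\Omega_0 &= \set{ x \in \Omega \; ; \; -10\log n \leq h(x) \leq \log n,
\ c_1 \leq |v(x)| \leq 2 }.
\end{align*}
Only points of $\Omega_0$ will be pushed. By (\ref{eq:rho}):
\begin{equation} \label{eq:sizes}
\rho \leq n^4 \mu \ \text{ on } \Omega_0, \qquad
\rho(\Omega) \leq n^2 \exp(2n^{4/5}).
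\end{equation}

Next we choose the scales. Starting from $\log^2 n$, apply the map
$T \mapsto (\log T)^2$ for as long as the result is at least $C_0$,
and list the numbers obtained in increasing order. This gives:
\[
C_0 \leq T_0 < T_1 < \dots < T_J = \log^2 n, \qquad
T_{j+1} = \exp(\sqrt{T_j}).
\]
Here $T_0$ and $T_1$ are bounded in terms of $C_0$ alone, so we may
require that $e^4\delta \leq T_1^{-5}$. For $1 \leq j \leq J$ put:
\[
\tau_j = 1/T_j, \qquad \Lambda_j = \exp(T_{j-1}^6), \qquad
t_j(x) = 2^{-j-2}(1+h(x)_+).
\]
Since $C_0$ and $n$ are large, the following hold:
\begin{equation} \label{eq:scales}
T_j \geq 16^j C_0, \quad J \leq \log\log n, \quad
\Lambda_j \leq T_{j+1}^{0.1} \ \ (j<J), \quad \Lambda_J \leq n.
\end{equation}
In particular $j \leq 2^j \leq T_j^{1/4}$.

Let $\eta \subset \Omega$ be a finite set. Give each $x \in \eta$ an
independent random \emph{colour}
$\chi(x) \in \set{1,\dots,J,\infty}$, equal to $j$ with probability
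$2^{-j}$ and to $\infty$ with probability $2^{-J}$. Let
$\Gamma_1,\dots,\Gamma_J$ be standard Gaussian vectors in $\M$,
independent of each other and of the colours. We define
\emph{demands} $d_j$ and \emph{pushes} $w_j$, which are random
functions on the whole of $\Omega_0$, together with random elements
$X_j,Y_j$ of $\M$. Start with $d_0 = (2-h)_+$, and write
$s_j = d_0+\dots+d_j$ and $s_{-1}=0$. For $j=1,\dots,J$ set:
\begin{align*}
w_j &= \min\set{s_{j-1},T_j} - \min\set{s_{j-2},T_{j-1}}, \\
X_j &= 2^j \sum_{x \in \eta \cap \Omega_0,\ \chi(x)=j}
w_j(x)\frac{v(x)}{|v(x)|^2} \; - \;
\int_{\Omega_0} w_j \frac{v}{|v|^2} \, d\rho, \\
Y_j &= X_j + \tau_j\Gamma_j, \qquad Z_j(x) = \scalar{v(x),Y_j}, \\
d_j &= \Lambda_j Z_j^2 \, \one\set{|Z_j| > t_j}.
\end{align*}
Observe that $0 \leq w_j \leq T_j$, and that $w_j(x)$ is a function of
$x$ and of $Z_1(x),\dots,Z_{j-1}(x)$. Also, $Y_1,\dots,Y_j$ do not
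depend on the points of colour greater than $j$. By (\ref{eq:scales}),
for $1 \leq i < j \leq J$:
\begin{equation} \label{eq:big-demand}
d_i(x) > T_j/j \quad \Longrightarrow \quad
|Z_i(x)| > \max\{t_i(x), T_j^{0.3}\}.
\end{equation}

Let $\EE'$ denote expectation over the colours and the Gaussians, with
$\eta$ fixed. For $x \in \eta$, let $\EE'_x$ denote the same
expectation conditioned on $\chi(x)=\infty$, so that $x$ takes no part
in the construction. Our final correction is:
\[
b = b(\eta) = \sum_{j=1}^J \EE' X_j = \sum_{j=1}^J \EE' Y_j.
\]

\begin{lem} \label{lem:push}
For every $x \in \eta \cap \Omega_0$:
\[
h(x) + \scalar{v(x),b} \geq \frac12 - n \sum_{j=1}^J
\EE'_x \Big[ Z_j(x)^2 \, \one\{|Z_j(x)| > \tau_j \log^{0.6} n\} \Big].
\]
\end{lem}

\begin{proof}
All functions below are evaluated at $x$. Let $\EE^i$ denote $\EE'$
conditioned on $\chi(x)=i$, so that $\EE^\infty = \EE'_x$. Clearly:
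\[
\EE^i Z_j = \EE'_x Z_j \ \ (i>j), \qquad
\EE^j Z_j = \EE'_x Z_j + 2^j \, \EE'_x w_j.
\]
Suppose that $i<j$. Giving $x$ the colour $i$ instead of $\infty$ has
the same effect on $(Y_1,\dots,Y_J)$ as translating $\Gamma_i$ by
$m = 2^iT_iw_iv/|v|^2$. The vector $m$ depends only on
$Y_1,\dots,Y_{i-1}$, and $|m|^2 \leq 4^iT_i^4/c_1^2 \leq T_i^5$. The
translation has likelihood ratio
$\exp(\scalar{m,\Gamma_i}-|m|^2/2)$, whose second moment is at most
$\exp(T_{j-1}^5)$. Let $R_j = |Z_j| \one\set{|Z_j|>t_j}$. Since
$1/(4t_j) \leq 2^j$, the Cauchy--Schwarz and arithmetic-geometric mean
inequalities give:
\[
\EE^i |Z_j| \leq t_j + \brac{e^{T_{j-1}^5} \, \EE'_x R_j^2}^{1/2}
\leq 2t_j + \Lambda_j \, \EE'_x R_j^2 = 2t_j + \EE'_x d_j.
\]
The same bound holds for $\EE'_x|Z_j|$. Averaging over the colour of
$x$, we obtain $\EE' Z_j \geq \EE'_x (w_j - d_j) - 2t_j$.

Now sum over $j$. We have $\sum_j w_j = \min\set{s_{J-1},T_J}$ and
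$\sum_j 2t_j \leq (1+h_+)/2$. Since $h + d_0 - (1+h_+)/2 \geq 1/2$, it
follows that:
\[
h + \scalar{v,b} \geq \frac12 - \EE'_x\big[ d_J + (s_{J-1}-T_J)_+ \big].
\]
On $\Omega_0$ we have $d_0 \leq T_J/J$, so
$(s_{J-1}-T_J)_+ \leq \sum_{i=1}^{J-1} d_i \one\set{d_i > T_J/J}$. To
conclude, use (\ref{eq:big-demand}) with $T_J^{0.3} = \log^{0.6} n$,
together with $t_J \geq \tau_J\log^{0.6} n$ and $\Lambda_j \leq n$.
\end{proof}


\section{Sub-Gaussian marginals} \label{sec:Poisson}

In this section $\eta$ is a Poisson process $\Pi$ on $\Omega$ with
intensity $\rho$. The points of distinct colours then form independent
Poisson processes (see \cite{LP} for this and the other standard facts
that we use). We will estimate moments of the following orders:
\[
p_J = 2\lceil n^{5/6} \rceil, \qquad
p_{j-1} = 4\lceil \log^3 n \rceil \, p_j.
\]
By (\ref{eq:scales}), $p_0 \leq n^{0.85}$.

We begin with a standard remark. If $k$ is even and $g$ is a standard
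Gaussian vector in $\RR^p$, then $\EE g_1^k \geq (k/e)^{k/2}$ and
$\EE|g|^k \leq (p+k)^{k/2}$. Hence the uniform probability measure
$\sigma$ on $S^{p-1}$ satisfies:
\begin{equation} \label{eq:sphere}
|z|^k \leq \brac{\frac{e(p+k)}{k}}^{k/2}
\int_{S^{p-1}} \scalar{z,\theta}^k d\sigma(\theta), \qquad z \in \RR^p.
\end{equation}

The next lemma shows that the measure of the set of points disturbed
by one round is small, not only on average but in very high moments.

\begin{lem} \label{lem:averaging}
Let $Y$ be a random vector in $\M$ with
$\norm{\scalar{a,Y}}_k \leq 2\tau\sqrt{k}$ for all unit vectors $a$
and all even $k \leq k_0$. Let $\nu \leq n^5\mu$ be a measure on
$\Omega_0$, and let $t : \Omega_0 \to [t_*,\infty)$ be measurable,
with $t_*>0$. If $m \leq n^{0.85}$ is a positive integer and
$m\log^2 n \leq k_0$, then:
\[
\big\Vert \, \nu\set{x \; ; \; |\scalar{v(x),Y}| > t(x)} \big\Vert_m
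\leq C\int \exp\brac{-\frac{c\,t_*\,t(x)}{\tau^2}} d\nu(x) + Cn^{-5}.
\]
\end{lem}

\begin{proof}
Markov's inequality, with $k$ the largest even integer not exceeding
$\min\{k_0,s^2/(2e\tau)^2\}$, gives for every unit vector $a$ and
$s>0$:
\begin{equation} \label{eq:tail}
\PP(\scalar{a,Y} > s) \leq C\exp(-cs^2/\tau^2) + Ce^{-k_0}.
\end{equation}
Since $-Y$ satisfies the same hypothesis, it suffices to treat the set
$E = \set{x \; ; \; \scalar{v(x),Y} > t(x)}$.

Fix a value of $Y$ with $\nu(E) \geq n^{-5}$. The normalized
restriction of $\nu$ to $E$ is at most $n^{10}\mu$. By Lemma
\ref{lem:v}(2), the mean of $v$ under this restriction has norm at
most $Cn^{-1/2}\log n$. If $x_1,\dots,x_m$ are independent samples
from it and $V = \sum_l v(x_l)$, then the mean of $|V|^2$ is at most
$4m + Cm^2n^{-1}\log^2 n \leq 8m$. So $|V| \leq 4\sqrt{m}$ with
probability at least $1/2$. Consequently, for every value of $Y$:
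\[
\nu(E)^m \leq n^{-5m} + 2\int \one\set{|V| \leq 4\sqrt{m}} \,
\one\Big\{\scalar{V,Y} > \sum_l t(x_l)\Big\} \, d\nu^{\otimes m}.
\]
Take expectations and apply (\ref{eq:tail}) for each fixed
$x_1,\dots,x_m$. As $(\sum_l t(x_l))^2/m \geq t_*\sum_l t(x_l)$, we
get:
\[
\EE\,\nu(E)^m \leq n^{-5m} +
C\brac{\int e^{-ct_*t/\tau^2} d\nu}^m + Cn^{5m}e^{-m\log^2 n}.
\qedhere
\]
\end{proof}

\begin{prop} \label{prop:Poisson}
Let $\eta = \Pi$. For $1 \leq j \leq J$, every unit vector $a \in \M$
and every even $k \leq p_{j-1}$:
\[
\norm{\scalar{a,X_j}}_k \leq \tau_j\sqrt{k}/20.
\]
\end{prop}

\begin{proof}
We use induction on $j$. Let $\nu$ be the measure
$\scalar{v,a}^2 d\rho$ on $\Omega_0$. By (\ref{eq:sizes}) we have
$\nu \leq n^5\mu$, and by (\ref{eq:rho}) and Lemma \ref{lem:v}(1):
\begin{equation} \label{eq:nu}
\int e^{-2h_+} d\nu \leq \int \omega(h) \, d\nu \leq \delta.
\end{equation}
We first claim that:
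\begin{equation} \label{eq:active}
\norm{\nu\set{w_j \neq 0}}_{k/2} \leq T_j^{-5}.
\end{equation}
For $j=1$ the set in question lies in $\set{h<2}$, so its measure is
at most $e^4\delta \leq T_1^{-5}$.

Let $j \geq 2$ and write $T = T_{j-1}$. By the induction hypothesis,
Lemma \ref{lem:averaging} applies to $Y_i$ for each $i<j$, with
$\tau=\tau_i$, $k_0=p_{i-1}$ and $m=k/2$. If $w_j(x) \neq 0$, then
$d_{j-1}(x)>0$ or $s_{j-2}(x)>T$. In view of (\ref{eq:big-demand}),
one of the following occurs.
\begin{itemize}
\item $d_0(x) > T/(j-1)$. Then $h(x) \leq -T^{0.7}$, and by
(\ref{eq:nu}) such points have $\nu$-measure at most
$\exp(-T^{0.7}/2)$.
\item $|Z_{j-1}(x)| > t_{j-1}(x)$. We use the lemma with $t=t_{j-1}$
and $t_* = 2^{-j-1}$. The exponent $ct_*t/\tau^2$ is at least
$cT^{3/2}(1+h_+)/16 \geq T^{0.6}+2h_+$.
\item $|Z_i(x)| > t(x) := \max\{t_i(x),T^{0.3}\}$ for some
$1 \leq i \leq j-2$. We use the lemma with $t_* = T^{0.3}$. The
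exponent is at least $cT_i^2(T^{0.6}+t_i)/2 \geq T^{0.6}+2h_+$.
\end{itemize}
By (\ref{eq:nu}), the left-hand side of (\ref{eq:active}) is at most
$Cj(e^{-T^{0.6}}+n^{-5})$. This is smaller than
$e^{-5\sqrt{T}} = T_j^{-5}$, which proves the claim.

Now condition on $Y_1,\dots,Y_{j-1}$. The points of colour $j$ form a
Poisson process of intensity $2^{-j}\rho$, and $\scalar{a,X_j}$ is the
centered sum over this process of
$f = 2^jw_j\scalar{v,a}/|v|^2$. Its conditional variance is:
\[
s^2 = 2^{-j}\int_{\Omega_0} f^2 d\rho \leq
2^jT_j^2c_1^{-4} \, \nu\set{w_j \neq 0}.
\]
By (\ref{eq:active}), $\norm{s}_k \leq \tau_j/80$. The logarithm of
the conditional Laplace transform of $\scalar{a,X_j}$ is:
\[
2^{-j}\int_{\Omega_0} (e^{\theta f}-1-\theta f) \, d\rho.
\]
Suppose that $|\theta| \leq n^{0.44}$. Then
$|\theta f| \leq n^{-0.05} \sqrt{n}\,|\scalar{v,a}|$. By
(\ref{eq:sizes}) and Lemma \ref{lem:v}(2), the region
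$\set{|\theta f|>1}$ contributes at most
$Cn^4\exp(-cn^{0.05}) \leq 1$. Its complement contributes at most
$\theta^2s^2$.

Let $\bar s = \max\set{s,\tau_j/80}$ and
$\theta = \sqrt{k}/\bar s \leq n^{0.44}$. We use the inequality
$z^k \leq (k/(e\theta))^k(e^{\theta z}+e^{-\theta z})$. It bounds the
conditional $k$-th moment of $\scalar{a,X_j}$ by
$2e(\bar s\sqrt{k})^k$. Taking expectations gives
$\EE\scalar{a,X_j}^k \leq 4e(\tau_j\sqrt{k}/80)^k$, and the
proposition follows.
\end{proof}


\section{Random lattices} \label{sec:lattice}

Let $L$ be a random lattice of covolume $9|K|/(\delta n^2)$,
distributed according to the $SL_n(\RR)$-invariant probability
measure. We need two classical facts. The first is the mean value
formula of Siegel \cite{Siegel} and Rogers \cite{Rogers}. For
$1 \leq s \leq n-1$ and every non-negative or integrable Borel
function $f$:
\begin{equation} \label{eq:Rogers}
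\EE \sum_{\substack{x_1,\dots,x_s \in L \\ \text{linearly independent}}}
f(x_1,\dots,x_s) = \int f \, d\rho^{\otimes s}.
\end{equation}
The second is the sharp form of Young's inequality
\cite{Beckner,BL}, which was also used in \cite{ABV}. For Borel sets
$E_0,E_1,E_2 \subset \RR^n$:
\begin{equation} \label{eq:Young}
\int_{E_1}\int_{E_2} \one_{E_0}(x+y) \, dx \, dy \leq
\Big(\frac{\sqrt3}{2}\Big)^n \big(|E_0|\,|E_1|\,|E_2|\big)^{2/3}.
\end{equation}

Call a tuple $(x_1,\dots,x_r)$ of distinct points of $\Omega$
\emph{admissible} if $x_2,\dots,x_r \in \Omega_0$. The empty tuple is
allowed. Let $G$ be the event that no point of $L \cap \Omega$ is in
the span of at most $p_0$ other points of $L \cap \Omega_0$. On $G$,
every admissible tuple in $L$ of length at most $p_0$ is linearly
independent.

\begin{lem} \label{lem:dependent}
Let $0 \leq r \leq p_0$, and let $I_r$ be the number of linearly
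independent admissible $r$-tuples in $L$. Then
$\EE[I_r\one_{G^c}] \leq e^{-n/10}$. In particular
$\PP(G^c) \leq e^{-n/10}$.
\end{lem}

\begin{proof}
On $G^c$ there is a dependent set of at most $p_0+1$ points of
$L \cap \Omega$, at most one of them outside $\Omega_0$. Extend a
given independent admissible tuple by points of this set, to a basis
$x_1,\dots,x_s$ of their joint span. Some point $x_0$ of the dependent
set is not in the basis. Hence $I_r\one_{G^c}$ is at most the number
of configurations of distinct lattice points $x_i \in E_i$,
$0 \leq i \leq s$, of the following kind. We have
$1 \leq s \leq 2p_0+1$, the points $x_1,\dots,x_s$ are independent and
$x_0$ is in their span, and all the sets $E_i$ equal $\Omega_0$ except
for at most two which equal $\Omega$. There are polynomially many
choices of $s$ and of the $E_i$. By (\ref{eq:sizes}):
\[
Q := \prod_{i=0}^s \max\set{1,\rho(E_i)} \leq e^{o(n)}.
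\]

Write $x_0 = \sum_{i} a_ix_i/q$, where $q \geq 1$ and
$a \in \ZZ^s$ satisfy $\gcd(q,a_1,\dots,a_s)=1$. The group
$\ZZ^s + \ZZ a/q$ contains $\ZZ^s$ with index $q$. Change variables
according to a basis of this group and apply (\ref{eq:Rogers}). The
expected number of configurations with given $(q,a)$ is then at most:
\[
q^{-n} \int \one_{E_0}\Big(\sum_i \frac{a_i}{q}x_i\Big)
\prod_{i=1}^s \one_{E_i}(x_i) \, d\rho^{\otimes s}.
\]
Let $m = \max\set{q,|a_1|,\dots,|a_s|}$. This expression is at most
$m^{-n}Q$. That is clear if $m=q$, and if $m=|a_i|$ it follows by
integrating first in $x_i$. Suppose that $m=1$. The points are
distinct and lie in an open half-space, so at least two of the $a_i$
are non-zero. Applying (\ref{eq:Young}) in these two variables gives
the bound $(\sqrt3/2)^nQ$. Summing over $(q,a)$, we obtain at most:
\[
Q\Big( 3^s(\sqrt3/2)^n + \sum_{m \geq 2} (2m+1)^{s+1}m^{-n} \Big)
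\leq (\sqrt3/2)^n e^{o(n)}.
\]
Since $\sqrt3/2 < e^{-1/10}$, the lemma follows.
\end{proof}

We now compare the construction of Section \ref{sec:corr} for
$\eta = L \cap \Omega$ with that for $\eta = \Pi$. Let $F$ be a
function of $\eta$, the colours and the Gaussians, and write:
\[
\Delta(F) = \big| \, \EE[\one_G F(L \cap \Omega)] - \EE F(\Pi) \, \big|.
\]
For $0 \leq j < J$, a \emph{statistic of level $j$} is a function of
the form:
\begin{equation} \label{eq:statistic}
F = \sum_{\mathbf x} g\Big( \mathbf x, \ \chi(\mathbf x), \
\big(\scalar{a_m(\mathbf x),Y_i}\big)_{m \leq p, \, i \leq j} \Big).
\end{equation}
The sum runs over all admissible $r$-tuples $\mathbf x$ in $\eta$
whose colours exceed $j$. The maps $a_m$ take values in $\M$, all
functions are Borel, $|g| \leq 1$, and $r,p \leq p_j$. Let $\eps_j$ be
the supremum of $\Delta(F)$ over all statistics of level $j$.
Polynomials in $X_j$ reduce to the previous level:

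\begin{lem} \label{lem:expand}
Let $1 \leq j \leq J$ and
$P = \sum_{\mathbf x} \Phi(X_j,\dots,X_j)$, where the sum runs over
the admissible $r$-tuples in $\eta$ whose colours exceed $j$. Assume
that $\Phi$ is an $l$-linear form on $\M$ of norm at most $n^l$, which
is a Borel function of $\mathbf x$, of $\chi(\mathbf x)$ and of
$(\scalar{a_m(\mathbf x),Y_i})_{m \leq p, \, i<j}$. If
$\max\set{r,p}+l \leq p_{j-1}$, then $\Delta(P) \leq n^{7l}\eps_{j-1}$.
\end{lem}

\begin{proof}
Substitute the definition of $X_j$ into each of the $l$ arguments.
Each argument now carries either a point of colour $j$ in
$\eta \cap \Omega_0$, or a variable integrated against $\rho$. Group
the terms according to which arguments are integrated and which of the
remaining points coincide. There are at most $(l+1)^l \leq n^l$
groups. The new points are distinct from those of $\mathbf x$, having
a different colour. For each new point or integration variable $z$,
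the factor $w_j(z)$ depends on the $Y_i$ only through
$\scalar{v(z),Y_i}$, $i<j$. Moreover $2^jw_j/|v| \leq n$. Thus, once
the integration variables are fixed, each group is $n^{2l}$ times a
statistic of level $j-1$. The integrations have total mass at most
$n^{4l}$.
\end{proof}

\begin{prop} \label{prop:compare}
For $0 \leq j < J$ we have $\eps_j \leq \exp(-p_j\log^2 n)$.
\end{prop}

\begin{proof}
Let $j=0$. After averaging over the colours, $F$ is the sum over
admissible tuples of a function $\bar g$ with $|\bar g| \leq 1$. Its
Poisson expectation is $\int \bar g \, d\rho^{\otimes r}$. By
(\ref{eq:Rogers}), this is also the expected sum of $\bar g$ over the
independent admissible tuples in $L$. On $G$ these are all the
admissible tuples. Lemma \ref{lem:dependent} therefore gives
$\eps_0 \leq e^{-n/10} \leq \exp(-p_0\log^2 n)$.

Let $j \geq 1$, let $F$ be as in (\ref{eq:statistic}), and put
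$k = p_{j-1}/2$, an even number. Denote by $\pi_{\mathbf x}$ the
orthogonal projection onto the span of the $a_m(\mathbf x)$. We
integrate out $\Gamma_j$. The term of $\mathbf x$ becomes
$\psi(X_j)$, where $\psi$ is the Gaussian smoothing at scale $\tau_j$
of a function bounded by $1$, and $\psi(z) = \psi(\pi_{\mathbf x}z)$.
The $l$-th derivative of a Gaussian density is that density times a
Hermite polynomial, whose $L_2$-norm is $\sqrt{l!}$. Hence for all $l$
and $t$:
\[
\Big| \frac{d^l}{dt^l} \psi(tz) \Big| \leq
\sqrt{l!} \, \big(|\pi_{\mathbf x}z|/\tau_j\big)^l.
\]
Let $P$ be the sum over $\mathbf x$ of the Taylor polynomials of
$\psi$ at $0$ of degree $k-1$, evaluated at $X_j$. Then:
\[
|\EE_{\Gamma_j}F - P| \leq R := \sum_{\mathbf x}
\frac{|\pi_{\mathbf x}X_j|^k}{\tau_j^k\sqrt{k!}}.
\]
It follows that:
\[
\Delta(F) \leq \Delta(P) + \Delta(R) + 2\,\EE R(\Pi).
\]
By polarization, the Taylor coefficient of degree $l$ is an $l$-linear
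form of norm at most $(eT_j)^l \leq n^l$. So Lemma \ref{lem:expand}
applies to each homogeneous part of $P$. It also applies to $R$, since
$k$ is even. Thus $\Delta(P)+\Delta(R) \leq n^{8k}\eps_{j-1}$.

In the Poisson model, $X_j$ is independent of the points whose colours
exceed $j$. The rank of $\pi_{\mathbf x}$ is at most $p_j \leq k$. By
Proposition \ref{prop:Poisson} and (\ref{eq:sphere}), for each fixed
$\mathbf x$:
\[
\frac{\EE|\pi_{\mathbf x}X_j|^k}{\tau_j^k\sqrt{k!}} \leq
\frac{(\sqrt{2ek}/20)^k}{(k/e)^{k/2}} \leq e^{-k}.
\]
By (\ref{eq:sizes}), the expected number of tuples is at most
$n^{5p_j}$. Altogether:
\[
\eps_j \leq n^{4p_{j-1}}\eps_{j-1} + 2n^{5p_j}e^{-p_{j-1}/2}.
\]
Since $p_{j-1} \geq 4p_j\log^3 n$, this completes the induction.
\end{proof}

\begin{cor} \label{cor:moments}
Let $\eta = L \cap \Omega$, let $1 \leq j \leq J$, and let
$k \leq p_J$ be even. For every unit vector $a \in \M$:
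\[
\EE\big[ \one_G \scalar{a,X_j}^k \big] \leq (\tau_j\sqrt{k})^k.
\]
For every Borel set $E \subset \Omega$ and every Borel map
$y \mapsto a(y)$ into the unit sphere of $\M$:
\[
\EE\Big[ \one_G \sum_{y \in L \cap E} \EE'_y\scalar{a(y),X_j}^k \Big]
\leq (1+\rho(E)) (\tau_j\sqrt{k})^k.
\]
\end{cor}

\begin{proof}
Apply Lemma \ref{lem:expand} to $\scalar{a,X_j}^k$, and to the sum of
$\scalar{a(y),X_j}^k$ over the points $y \in \eta \cap E$ of colour
$\infty$. The mean of the latter over the colours and the Gaussians is
$2^{-J}\sum_y \EE'_y\scalar{a(y),X_j}^k$. By Proposition
\ref{prop:Poisson}, the two Poisson expectations are at most
$(\tau_j\sqrt{k}/20)^k$ and $2^{-J}\rho(E)(\tau_j\sqrt{k}/20)^k$,
respectively. By Proposition \ref{prop:compare}, the error satisfies
$2^Jn^{7k}\eps_{j-1} \leq n^{-k} \leq (\tau_j\sqrt{k})^k/2$.
\end{proof}


\section{Dense packings} \label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
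Let $b = b(L \cap \Omega)$, $B = n^{-1/2}Wb$ and $A = SB$. Write
$\eps = 1/C_0$, so that $2^j\tau_j \leq \eps$. For even $k$, Jensen's
inequality gives:
\[
\scalar{a,b}^k \leq \sum_{j=1}^J 2^{-j} \,
\EE'\big(2^j\scalar{a,X_j}\big)^k.
\]
A point outside $\Omega_0$ takes no part in the construction, whatever
its colour. Hence Corollary \ref{cor:moments} yields, for even
$k \leq p_J$, unit vectors $a$ and $a(y)$, and
$E \subset \Omega \setminus \Omega_0$:
\begin{gather}
\EE\big[\one_G\scalar{a,b}^k\big] \leq (\eps\sqrt{k})^k,
\label{eq:b1} \\
\EE\Big[\one_G\sum_{y \in L \cap E}\scalar{a(y),b}^k\Big] \leq
(1+\rho(E))(\eps\sqrt{k})^k. \label{eq:b2}
\end{gather}
We show that with positive probability, $G$ holds together with the
conclusions of the first four steps below.

\medskip
\noindent\emph{Step 1: there are no exceptional points.} Almost surely
no non-zero point of $L$ lies in a given null set. By (\ref{eq:Rogers})
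with $s=1$, by (\ref{eq:rho}) and by Lemma \ref{lem:v}(3), the
expected number of points $y \in L \setminus \Omega_0$ with $y_1>0$
and $h(y) \leq \log n$ is at most $n^{-3} + Cn^4\exp(-cn^{1/4})$. For
a suitable universal $C_1$, which does not depend on $C_0$, the
expected number of $y \in L$ with $|y| > C_1(\sqrt{n}+h(y)_+)$ is at
most:
\[
\sum_{l \geq 0} n^2e^{2l+2} \mu\set{|y| > C_1(\sqrt{n}+l)}
\leq Cn^2e^{-\sqrt{n}}.
\]
So with probability $1-o(1)$ there are no points of either kind.

\medskip
\noindent\emph{Step 2: $h(y)+\scalar{v(y),b} > 0$ for all
$y \in L \cap \Omega$.} First consider $\Omega_0$, and take
$k = 2\lceil \log n \rceil$. For $y \in \Omega_0$ we have:
\[
Z_j(y)^k \leq 2^k\big(\scalar{v(y),X_j}^k +
\tau_j^k\scalar{v(y),\Gamma_j}^k\big), \qquad |v(y)| \leq 2.
\]
By Corollary \ref{cor:moments} and (\ref{eq:Rogers}):
\[
\EE\Big[\one_G\sum_{y \in L \cap \Omega_0}\EE'_yZ_j(y)^k\Big]
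\leq n^4(C\tau_j\sqrt{k})^k.
\]
Note that $z^2\one\set{|z|>s} \leq s^2(z/s)^k$. Therefore the sum over
all $y \in L \cap \Omega_0$ of the terms subtracted in Lemma
\ref{lem:push}, multiplied by $\one_G$, has expectation at most
$n^7(C\log^{-0.1} n)^k = o(1)$. By Markov's inequality, the assertion
holds on $\Omega_0$ with probability $1-o(1)$.

By Step 1, any other point $y \in L \cap \Omega$ satisfies
$l \leq h(y) < l+1$ for an integer $l$ between
$\lfloor \log n \rfloor$ and $n^{4/5}$. It also satisfies
$|v(y)| \leq |y|/\sqrt{n} \leq 3C_1\sqrt{l}$. If the assertion fails
at $y$, then $|\scalar{a(y),b}| \geq \sqrt{l}/(3C_1)$, where
$a = v/|v|$. The $l$-th layer has $\rho$-measure at most
$n^2e^{2l+2}$. By (\ref{eq:b2}) with $k=2l$, the probability that $G$
holds and this occurs in some layer is at most:
\[
\sum_{l \geq \lfloor \log n \rfloor} 2n^2e^{2l+2}
\big(3\sqrt2\,C_1\eps\big)^{2l} = o(1),
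\]
provided that $\eps$ is small enough.

\medskip
\noindent\emph{Step 3: $\norm{B} \leq n^{1/12}$, and
$|Bz| \leq 30\eps|z|$ for all $z$ in the set $\mathcal N$ of Lemma
\ref{lem:net}.} Take $k=p_J$. For unit vectors $\xi,\theta \in \RR^n$
we have $\scalar{\xi,B\theta} =
n^{-1/2}\scalar{W(\xi \otimes \theta),b}$. By (\ref{eq:b1}) and
(\ref{eq:sphere}):
\[
\EE\big[\one_G|B\theta|^k\big] \leq (3\eps)^k.
\]
As $\mathcal N$ has at most $e^k$ points, the second assertion fails
on $G$ with probability at most $(e/10)^k$. Next, apply
(\ref{eq:sphere}) to $z = B^*\xi$, where $\xi$ is a unit vector with
$|B^*\xi| = \norm{B}$. Since $|\scalar{z,\theta}| \leq |B\theta|$:
\[
\EE\big[\one_G\norm{B}^k\big] \leq (2en/k)^{k/2}(3\eps)^k
\leq (5\eps n^{1/12})^k.
\]
Hence the first assertion also holds with probability $1-o(1)$.

\medskip
\noindent\emph{Step 4: $0 < |\det(I+A)| \leq 2$.} The entries of $A$
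are $n^{-1/2}\scalar{W(Se_i \otimes e_j),b}$, and
$\tr A = n^{-1/2}\scalar{WS,b}$. By (\ref{eq:S-small}) and
(\ref{eq:b1}) with $k=2$, both $\EE[\one_G|A|^2]$ and
$\EE[\one_G(\tr A)^2]$ are at most $8\eps^2$. So $|A| \leq 1/2$ and
$|\tr A| \leq 1/2$ on $G$, except with probability $64\eps^2 \leq 1/2$.
In that case $I+A$ is invertible, and:
\[
\det(I+A)^2 = \det(I+A+A^*+A^*A) \leq \exp(2\tr A+|A|^2) \leq 4.
\]

\medskip
\noindent\emph{Step 5: conclusion.} Fix a lattice $L$ with all of the
above properties. Suppose that $y \in L$ is non-zero and that
$y' = y+Ay$ belongs to $K$. By symmetry we may assume that $y_1>0$.
By (\ref{eq:Lip}) we have $h(y) \leq |By|$. By (\ref{eq:S-small}) and
Step 3:
\[
|By| \leq |By'| + \norm{B}\,\norm{S}\,|By| \leq |By'| + |By|/2.
\]
Choose $z \in \mathcal N$ with $|y'-z| \leq 24n^{2/3}$. Then
$|z| \leq 2|y|+24n^{2/3}$, and by Steps 3 and 1:
\begin{align*}
h(y) \leq 2|By'| &\leq 60\eps|z| + 48n^{3/4} \\
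&\leq 120\eps C_1\big(\sqrt{n}+h(y)_+\big) + 50n^{3/4}.
\end{align*}
Since $120\eps C_1 \leq 1/2$, we find that $h(y) \leq n^{4/5}$, that
is, $y \in \Omega$. But then Step 2 and (\ref{eq:convex}) give
$h(y')>0$, contradicting $y' \in K$.

Thus the lattice $(I+A)L$ meets $K$ only at the origin, and its
covolume is at most $18|K|/(\delta n^2)$. If $|K| \leq \delta n^2/18$,
this covolume is at most one, and a dilation makes it equal to one.
The theorem follows.
\end{proof}

We end with a comment on the order $n^2$. It enters through the
dimension of $\M$, in Lemma \ref{lem:v}(1) and in (\ref{eq:nu}), and
the argument above gives nothing beyond it. For the Euclidean ball,
Theorem \ref{thm:main} is Klartag's theorem, and \cite{GGS} shows that
the order $n^2$ is not optimal for that body. We make no claim as to
whether it is optimal for the worst centrally-symmetric body.

\end{document}
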